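\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\M}{\mathcal M}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bsm}{\boldsymbol m}
\newcommand{\bsz}{\boldsymbol z}
\newcommand{\one}{\mathbf 1}
\newcommand{\rd}{\,\mathrm d}
\newcommand{\cut}[1]{\|#1\|_{\square}}

\begin{document}
\title{Rank-1 lattice rules attaining Zaremba's conjectured exponent in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Averaging over generating vectors yields $N$-point lattice rules in dimension $s$ with Zaremba index $\rho\gg N/(\ln N)^{s-1}$. The conjectured order is $N/(\ln N)^{s-2}$. We attain the conjectured exponent for $s=3$: for every $\delta>0$ and all large $X$ there is a rank-1 rule with $X\le N\le 2X$ and $\rho\ge N/(\ln N)^{1+\delta}$. For every smoothness $\alpha>1$, the same rule has worst-case error $O(N^{-\alpha}(\ln N)^{\alpha+1+\alpha\delta})$ in the Korobov space, where Bakhvalov's bound of 1959 is $O(N^{-\alpha}(\ln N)^{2\alpha})$. The proof finds the rows of a basis matrix of the dual lattice as a triangle in a sparse quasirandom graph.
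\end{abstract}

\section{Introduction}

We study the approximation of the integral of a periodic function over $[0,1]^s$ by a \emph{rank-1 lattice rule}
\[
Q_N(f,\bsz)=\frac1N\sum_{k=0}^{N-1}f\Big(\Big\{\frac{k\bsz}N\Big\}\Big),\qquad \bsz\in\Z^s .
\]
These rules go back to Korobov \cite{Kor} and Hlawka \cite{Hla}; see \cite{Nie,DKP} for the theory. Their quality is governed by the \emph{Zaremba index}
\[
\rho(N,\bsz)=\min\{r(\bsm):\ \boldsymbol 0\ne\bsm\in\Z^s,\ \bsm\cdot\bsz\equiv0\ (\mathrm{mod}\ N)\},\qquad
r(\bsm)=\prod_{i=1}^s\max(1,|m_i|).
\]

Averaging over $\bsz$ gives rules with $\rho\gg N/(\ln N)^{s-1}$, see \cite{Zar}, and with error $O(N^{-\alpha}(\ln N)^{\alpha(s-1)})$ for smoothness $\alpha$, see \cite{Bak}. The usual search algorithms also compare with an average. This includes the smoothness-independent constructions of Ebert, Kritzer, Nuyens and Osisiogu \cite{EKNO}, which prompted the present work. One would like to know how much better than the average a generating vector can be. A conjecture usually attributed to Zaremba says that
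\begin{equation}\label{conj}
\rho\gg N/(\ln N)^{s-2}
\end{equation}
is possible, and this order is the yardstick in numerical searches \cite{LS}.

For $s=2$ the Fibonacci rules satisfy \eqref{conj}, and the difficulty lies in prescribing $N$. On that problem see Bourgain and Kontorovich \cite{BK}, Moshchevitin, Murphy and Shkredov \cite{MMS}, and the recent preprints \cite{Shk,Zha}. For $s\ge3$ we know of no published improvement of the exponent $s-1$, even along a sequence of freely chosen $N$. The closest results concern real vectors. Badziahin \cite{Bad} gained one logarithm, up to a double logarithm, in the analogous problem on multiplicatively badly approximable pairs, and Fregoli and Kleinbock \cite{FK} did so in all dimensions. Their Cantor set constructions fix one digit at a time. This does not carry over to lattice rules, because changing $\bsz$ by one unit already affects a positive proportion of all the conditions.

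In this paper we prove \eqref{conj} for $s=3$ up to a factor $(\ln N)^{\delta}$, for some $N$ in every large dyadic interval. The idea is as follows. Put $n\approx\frac13\ln N$. The inequality $\rho\gg\varepsilon N$ says that the dual lattice misses about $n^2$ boxes, whose shapes fill a triangular region. Each box is hit with probability about $\varepsilon$, so the union bound needs $\varepsilon\ll n^{-2}$. We cut the region into three parts, each of which essentially involves only two of the three rows of a basis matrix. A good lattice is then a triangle in a tripartite graph. For $\varepsilon$ close to $1/n$ this graph is very sparse. We show that its three edge sets lie below short chains of increasingly dense quasirandom graphs, which is enough to count triangles. Quasirandomness is first proved, by harmonic analysis, when one of the two rows is a real vector. It is then transferred to integer rows.

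Several ingredients are borrowed. Counting relative to a pseudorandom majorant is due to Green and Tao \cite{GT} and was developed by Conlon, Fox and Zhao \cite{CFZ}. Dense models are obtained by duality, as in \cite{Gow}. Our mixing estimate uses Kazhdan's shearing argument (see \cite{HT}) and the averaging over directions familiar from Marstrand's projection theorem. Hypothesis \eqref{H} below is modelled on the induction in the Lov\'asz local lemma.

Section~\ref{sec:space} fixes the function space and states the result. Section~\ref{sec:aux} collects the tools, and Section~\ref{sec:con} contains the construction. Two of the lemmas are proved in the appendix. We write $A\ll B$ for $A=O(B)$, $A\asymp B$ for $A\ll B\ll A$, and $A\sim B$ for $A=(1+o(1))B$.

\section{Function space setting and good lattice rules}\label{sec:space}

\subsection{The worst-case error}

Let $\alpha>1$ and let $\gamma_{\mathfrak u}>0$, $\mathfrak u\subseteq\{1,\dots,s\}$, be weights. As in \cite{EKNO}, the Korobov space $E^\alpha_{s,\boldsymbol\gamma}$ carries the norm $\sup_{\bsm}|\hat f(\bsm)|\,r(\bsm)^\alpha/\gamma_{\operatorname{supp}\bsm}$. The worst-case error of $Q_N(\cdot,\bsz)$ on its unit ball is
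\begin{equation}\label{wce}
e_{N,s,\alpha,\boldsymbol\gamma}(\bsz)=\sum_{\bsm\ne\boldsymbol0,\ \bsm\cdot\bsz\equiv0\ (\mathrm{mod}\ N)}\gamma_{\operatorname{supp}\bsm}\,r(\bsm)^{-\alpha},
\end{equation}
see \cite[Theorem 1]{EKNO}. It is always $\gg N^{-\alpha}(\ln N)^{s-1}$, see \cite{DKP}.

\subsection{The existence of good rules in dimension three}

\begin{theorem}[Zaremba's exponent for $s=3$]\label{main}
Let $0<\delta\le1$ and $X\ge X_0(\delta)$. There are an integer $N\in[X,2X]$ and a vector $\bsz\in\Z^3$ such that
\[
\rho(N,\bsz)\ge\frac N{(\ln N)^{1+\delta}}
\]
and, simultaneously for all $\alpha>1$ and all weights,
\[
e_{N,3,\alpha,\boldsymbol\gamma}(\bsz)\le C(\alpha,\boldsymbol\gamma,\delta)\,\frac{(\ln N)^{\alpha+1+\alpha\delta}}{N^\alpha}.
\]
\end{theorem}

\section{Auxiliary results}\label{sec:aux}

Put $\vartheta=\delta/10$. Let $n$ be a large real number and
\[
K=n^{\vartheta},\qquad\varepsilon=n^{-1}K^{-5},\qquad t_*=\tfrac13\ln(1/\varepsilon).
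\]
Constants may depend on $\vartheta$, and $c>0$ is a small constant that may change from line to line. All $o(\cdot)$ terms refer to $n\to\infty$ and are uniform. The letter $w$ always denotes a number $w\ge K$, so $n^{O(1)}\le e^{o(w)}$, and we put $w_a=K^aw$. Every induction below has $O(1/\vartheta)$ steps, so constants may deteriorate at each step.

\subsection{Random matrices and penalties}

Let $\M$ be the set of real $3\times3$ matrices $M=(M_1,M_2,M_3)$ with rows $M_i$ and $\det M>0$. Functions on $\M$ are Borel and right invariant under $\Gamma=\SL_3(\Z)$, and integrals are over $\M/\Gamma$. For $t\in\R^3$ put
\[
a_t=\operatorname{diag}(e^{t_1},e^{t_2},e^{t_3}),\qquad \ell_t(M)=\min_{0\ne x\in\Z^3}\|a_t^{-1}Mx\|_\infty .
\]
The letters $t$ and $\tau$ denote points of the plane $t_1+t_2+t_3=0$, in which $|S|$ is the area of $S$.

For $I\subseteq\{1,2\}$ let $\lambda^I$ be the product of counting measure on primitive integer vectors for the rows in $I$ and Lebesgue measure for the other rows. We call the latter rows \emph{real}. For a real row $k$ let $M^{(k)}$ be $M$ with row $k$ divided by $\det M$. Multiplying that row by $D$ multiplies $\lambda^I$ by $D^3$. Hence $M\mapsto(\det M,M^{(k)})$ maps $\lambda^I$ to a product $D^2\rd D\otimes\PP^I$. The measure $\PP^I$ is the weak limit of $\eta^{-1}\lambda^I|_{\{1\le\det\le1+\eta\}}$, so it does not depend on $k$. It is finite (see the appendix), and we normalize $\lambda^I$ so that $\PP^I$ is a probability measure, with expectation $\E^I$. If $M_1,M_2$ are integral, $q(M)$ is the greatest common divisor of the entries of $M_1\times M_2$.

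\begin{lemma}\label{small}
For $y>0$ we have $\PP^I(\ell_t\le y)\ll y^{3-|I|}\prod_{i\in I}(y+e^{-t_i})$ and $\PP^{\{1,2\}}(q\ge y)\ll1/y$.
\end{lemma}
\begin{proof}See the appendix.\end{proof}

Define
\[
C_k(\tau,x)=\{t:\ t_k-\tau_k\ge t_i-\tau_i+x\text{ for }i\ne k\},\qquad\tau^j=(j,j,-2j),
\]
and $\Omega_j=C_3(\tau^j,0)\cap\{t_1,t_2\ge t_*\}$. The three cones $C_k(\tau,0)$ tile the plane, and $C_3(\tau,x)=C_3(\tau-\tau^{x/3},0)$. The set $\Omega_j$ has diameter $O(j)$.

Let $p_t=\max(0,\min(1,2-\varepsilon^{-1/3}\ell_t))$. For $0\le\kappa\le K$, measurable $S\subseteq\Omega_n$ and $\det M=1$ put
\[
W_S(M)=\exp\Big(-\kappa\int_Sp_t(M)\rd t\Big),\qquad Z^I(S)=\E^IW_S,\qquad\mu^I_S=W_S/Z^I(S).
\]
On $\M$ we set $W_S^{(k)}(M)=W_S(M^{(k)})$, and $W_S$ means $W^{(3)}_S$. The entries of $a_t^{-1}ha_t$ are $h_{il}e^{t_l-t_i}$. So for $\det h=\det M=1$,
\begin{equation}\label{lip}
|\ln W_S(hM)-\ln W_S(M)|\ll n^3\sup_{t\in S}\max_{i,l}|h_{il}-\delta_{il}|\,e^{t_l-t_i}.
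\end{equation}

Until Section~\ref{sec:close}, where it is proved, we assume
\begin{equation}\label{H}
\E^I[\mu^I_Sp_t]\le K\varepsilon\qquad\text{for all }I\subseteq\{1,2\},\ S\subseteq\Omega_n,\ t\in\Omega_n.\tag{H}
\end{equation}
For $S'\subseteq S$ we have $Z^I(S)/Z^I(S')=\E^I[\mu^I_{S'}W_{S\setminus S'}]$. Jensen's inequality and \eqref{H} give
\begin{equation}\label{Z}
1\le Z^I(S')/Z^I(S)\le L,\qquad\mu^I_S\le L\mu^I_{S'},\qquad\text{where }L=\exp\big(|S\setminus S'|/(nK^3)\big).
\end{equation}
Here $L=e^{o(w)}$ if $|S\setminus S'|\ll nK^2w$, and $L\sim1$ if $|S\setminus S'|\ll nK$.

\subsection{Boxes, test functions and a counting lemma}

For $g\in\M$ and $0<\sigma\le1/10$ put
\[
B_i(g)=B_i(g;\tau,\sigma)=\{e^{\tau_i}x\,a_\tau^{-1}g:\ x\in\R^3,\ \|x-e_i\|_\infty\le\sigma\}.
\]
This is a neighbourhood of the row $g_i$, and we call $x$ the \emph{box coordinates}. We write $M\in B(g)$ if $M_i\in B_i(g)$ for all $i$.

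\begin{definition}[Test functions]
Let $\|\Phi\|_\tau$ be the infimum of all $L$ with the following property. For each $g\in\M$, the function $\Phi(M_1,M_2,g_3)$ on $B_1(g)\times B_2(g)$, with $\sigma=1/100$, is an average of functions $Lf(M_1)f'(M_2)$ with $|f|,|f'|\le1$. A \emph{test function} is a real function of finite norm that vanishes unless $\det M$ lies in a fixed compact subset of $(0,\infty)$. Constants may depend on this subset.
\end{definition}

The norm is submultiplicative and dominates the supremum norm. We have $\|\Phi\|_{\tau-\tau^x}\le\|\Phi\|_\tau$ for $x\ge0$, since the boxes shrink. By cutting $B_1$ and $B_2$ into $O(1)$ pieces, we may enlarge the boxes to $\sigma=1/10$ and replace $g_3$ by any point of $B_3(g)$, at the cost of a constant factor. By Fourier expansion in $M_2$, a function whose first ten derivatives in the box coordinates of $M_2$ are $O(L)$, together with the function itself, has a representation as above with constant $O(L)$.

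Let $\sigma\le1/100$. The \emph{box space} $\B=\B^I(\tau,\sigma)$ consists of the pairs $(g,M)$ modulo $\Gamma$ with $g\in\SL_3(\R)$ and $M\in B(g)$. It carries the measure $\rd g\rd\lambda^I(M)$, normalized to total mass one. Given $g$, the rows of $M$ are independent. We write $[F]_k$ for the Lebesgue average of $F$ over $M_k\in B_k(g)$. We need five simple facts.

\begin{itemize}
\item[(B1)] By invariance of Haar measure, the $\lambda^I$-density of $M$ depends only on $\det M$, which is $1+O(\sigma)$. The mass before normalization is $\asymp\sigma^9$, and $M^{(3)}$ has law $\PP^I$.
\item[(B2)] Consequently $\int\Psi\rd\lambda^I=c_\sigma\int_0^\infty\E_\B\Psi(M_1,M_2,DM_3)\,D^2\rd D$ with $c_\sigma\asymp1$.
\item[(B3)] If $|f|,|f'|\le1$, then $\E_\B[F(M)f(g,M_1)f'(g,M_2)]=\int F\Phi\rd\lambda^I$ for a test function with $\|\Phi\|_\tau\ll\sigma^{-9}$. It is obtained by integrating out $g$.
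\item[(B4)] In the box coordinates of row $i$, the integer vectors form $e^{-\tau_i}$ times the lattice dual to $a_\tau^{-1}g\Z^3$. By the transference theorem \cite{Cas}, its covering radius is $\ll e^{-\tau_i}/\ell_\tau(g)$. Also $\ell_\tau(g)\asymp\ell_\tau(M)$.
\item[(B5)] If $t\in C_k(\tau,0)$, moving row $k$ in its box changes $\ell_t$ by a factor $1+O(\sigma)$. If $S\subseteq C_k(\tau,0)$ and $\sigma\le n^{-4}$, then $W_S=(1+O(n^3\sigma))[W_S^{(k)}]_k$ by \eqref{lip}.
\end{itemize}

Now consider any probability space with variables $g,M_1,M_2,M_3$, where the $M_i$ are independent given $g$. A \emph{kernel of type $k$} is a bounded function not depending on $M_k$. For type 3 its cut norm is
\[
\cut F=\sup_{|f|,|f'|\le1}|\E[Ff(g,M_1)f'(g,M_2)]|,
\]
and likewise for the other types. By separability, such suprema may be taken separately for each value of the conditioning variables, with measurable near-optimal choices.

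\begin{definition}[Regular kernels]
A kernel $\nu\ge0$ is \emph{$w$-regular} if there are nonnegative kernels $\nu=\nu^0,\nu^1,\dots,\nu^J=1$ of the same type, with $J=O(1)$, such that
\[
\cut{\nu^a-1}\le e^{-cw_a},\qquad\nu^a\le e^{o(w_a)}\nu^{a+1}\qquad(0\le a<J).
\]
\end{definition}

Chains may be padded with ones. The mean of two $w$-regular kernels of the same type is $w$-regular. Regularity also survives a change of measure with a bounded density that depends only on $g$.

\begin{lemma}[Counting lemma]\label{count}
For $k=1,2,3$ let $\nu_k$ and $F_k$ be kernels of type $k$, with $\nu_k$ $w$-regular and $|F_k|\le1+\nu_k$. Then
\[
|\E[F_1F_2F_3]|\ll\min_k\cut{F_k}+e^{-cw}.
\]
In particular $\E[\nu_1\nu_2F_3]=\E F_3+O(e^{-cw})$.
\end{lemma}
\begin{proof}See the appendix.\end{proof}

\subsection{A mixing estimate}

Let $I\subseteq\{2\}$. The matrices in $\SL_3(\R)$ with second row $e_2$ form a group $\SL_2(\R)\ltimes\R^2$. It acts unitarily on $L^2(\lambda^I)$ by left multiplication and preserves the determinant. Let $\bar\Phi$ be the mean of $\Phi$ on the level sets of the determinant.

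We use two classical facts. First, a unitary representation of $\SL_2(\R)\ltimes\R^2$ without nonzero $\R^2$-fixed vectors is tempered on $\SL_2(\R)$, that is, weakly contained in the regular representation \cite[Chapter V]{HT}. Second, the complement of the constants in $L^2(\SL_2(\R)/\SL_2(\Z))$ is tempered, as the modular surface has no exceptional eigenvalues \cite{Iwa}. The $\R^2$-fixed functions of mean zero in $L^2(\PP^I)$ form this second representation if $I=\{2\}$. They vanish if $I=\emptyset$, by Moore's ergodicity theorem. So $\SL_2(\R)$ is tempered on $\{\Phi:\bar\Phi=0\}$.

Let $u_{il}(x)$ add $xe^{\tau_i-\tau_l}M_l$ to row $i$. Let $\Pi$ be the projection-valued spectral measure of the $\R^2$-action $u(x)=u_{12}(x_2)u_{13}(x_3)$, with spectral variable $\xi=(\xi_2,\xi_3)$. Fix a smooth probability density $\varphi$ supported in $[-\frac1{100},\frac1{100}]$. Put
\begin{align*}
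A_l\Phi(M)&=\int\Phi(u_{3l}(xe^w)M)\,\varphi(x)\rd x\qquad(l=1,2),\\
A\Phi(M)&=\int(A_1A_2\Phi)(M_1,M_2,DM_3)\,D^3\varphi(D-1)\rd D .
\end{align*}
Since $A_1$ and $A_2$ commute, $\|A\Phi\|_2\ll\min_l\|A_l\Phi\|_2$.

\begin{lemma}\label{mix}
Let $I\subseteq\{2\}$, $w\le\tau_2$ and $\tau'=\tau-\tau^{2w/3}$. Let $\Phi$ be a test function with $\|\Phi\|_\tau\le1$.
\begin{itemize}
\item[\rm(a)] We have $\|A(\Phi-\bar\Phi)\|_2\le e^{-cw}$.
\item[\rm(b)] Let $R\ge1$. If $|W|\le1$ and $|W(u(x)M)-W(M)|\le R|x|$ in the determinant range of $\Phi$, then
$\|A(W\Phi)\|_2\ll e^{-cw}+\|\Pi(|\xi|\le Re^{3w})\Phi\|_2$.
\item[\rm(c)] We have $\|A\bar\Phi\|_{\tau'}\le e^{O(w)}$, and $\|A\Psi\|_{\tau'}\le e^{O(w)}\|\Psi\|_{\tau'}$ for every test function $\Psi$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\Lambda=e^{w/2}$. We treat three spectral regions, which together cover the plane.

\emph{Step 1: $E_0=\{|\xi|\le\Lambda\}$.} The elements $a=u_{31}(2e^{3w/4})$ and $b=u_{13}(2e^{-3w/4})$ freely generate a discrete subgroup of $\SL_2(\R)$. Let $P_a$ and $P_b$ be the averages of their first $H=\lceil e^{w/8}\rceil$ powers. In the regular representation, let $P$ be the projection onto the words that begin with a nonzero power of $b$. Each coset $\langle b\rangle x$ has exactly one word not of this kind, and each coset $\langle a\rangle x$ has at most one word of this kind. Hence $\|(1-P)P_b\|$ and $\|P_aP\|$ are at most $H^{-1/2}$, so $\|P_aP_b\|\le2H^{-1/2}$. The last bound holds in every tempered representation. Moreover $\|A_1(1-P_a)\|$ and $\|(1-P_b)\Pi(E_0)\|$ are $O(He^{-w/4})$. Thus $\|A_1\Pi(E_0)(\Phi-\bar\Phi)\|_2\le e^{-cw}$.

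\emph{Step 2: $E_1=\{\xi_2\ne0,\ |\xi_3|\le3\Lambda|\xi_2|\}$.} Conjugation by $u_{32}(x)$ acts on the spectrum by $\xi_3\mapsto\xi_3\pm x\xi_2$. For $|x|>6\Lambda$ this moves $E_1$ off itself, so $u_{32}(x)$ maps the range of $\Pi(E_1)$ into its orthogonal complement. Expanding the square gives $\|A_2\Pi(E_1)\|^2\ll\Lambda e^{-w}$.

\emph{Step 3: $E_2=\{|\xi|>\Lambda,\ |\xi_3|>\Lambda|\xi_2|\}$.} We claim that $\|\Pi(E_2)\Phi\|_2\le e^{-cw}$. Fix a Schwartz probability density whose Fourier transform is supported in a small disc. Let $\varsigma$ be its convolution with the indicator of the $\Lambda^{1/2}$-neighbourhood of $E_2$. Then $0\le\varsigma\le1$, $\varsigma\ge\frac12$ on $E_2$, and $\varsigma(\xi)\ll1/\Lambda$ unless $|\xi_2|\ll\Lambda^{-1/2}|\xi|$.

The operator $V=\int\varsigma\rd\Pi$ is convolution along $u(x)$ with a distribution supported in that small disc. We compute $\|V\Phi\|_2^2$ by (B2), with a small constant $\sigma$. For fixed $g$, $M_3$ and $D$, convexity allows us to take $\Phi=f(M_1)f'(M_2)$, with $f$ supported in a box. In box coordinates, Plancherel's theorem bounds the integral of $|V\Phi|^2$ over $M_1$ by a constant times
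\[
\int_{\R^3}|\hat f(\zeta)|^2\,\varsigma(\zeta\cdot M_2,\zeta\cdot DM_3)^2\rd\zeta\ll1 .
\]
For each $\zeta\ne0$, the second factor is $O(\Lambda^{-2})$ unless $M_2$ lies in a slab of width $O(\Lambda^{-1/2})$. This slab has measure $O(\Lambda^{-1/2}\operatorname{vol}B_2(g))$ in $B_2(g)$. That is clear if row 2 is real, and otherwise it follows from (B4) when $\ell_\tau(g)\ge1/\Lambda$. The remaining $g$ have probability $O(1/\Lambda)$ by Lemma~\ref{small}. The claim follows.

The three steps prove (a), since $\bar\Phi$ has spectrum $\{0\}$.

For (b), convolve $W$ along $u(x)$ to obtain $W'$ with spectrum in $|\xi|\le Re^w$ and $|W-W'|\ll e^{-w}$. By Step 3 it is enough to treat the part of $\Phi$ with $|\xi|>Re^{3w}$ and $|\xi_3|\le\Lambda|\xi_2|$. There $|\xi_2|\gg Re^{5w/2}$. So the product of this part with $W'$ has spectrum in $E_1$, and Step 2 applies.

For (c), note that $A\bar\Phi$ is a function of $\det M$ with bounded derivatives. Further, $A\Psi(M_1,M_2,g_3)$ is an integral of $\Psi(M_1,M_2,y)$ over $y\in B_3(g;\tau',1/10)$. In box coordinates, the density of $y$ and its first ten derivatives in $M_2$ are at most $e^{O(w)}$. Now use submultiplicativity for each $y$.
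\end{proof}

\section{Construction of the lattice rules}\label{sec:con}

\subsection{Cones with a real row}

The weight $\mu_S^I$ may be far too sparse for Lemma~\ref{mix} to be applied directly. The way around this is that the square of a test function is again a test function.

\begin{proposition}\label{flat}
Let $I\subseteq\{2\}$, $w\le\tau_2\le n$, $S\subseteq\Omega_n\cap C_3(\tau,2w)$ and $|S|\ll nK\tau_2$. Put $\tau'=\tau-\tau^{2w/3}$.
\begin{itemize}
\item[\rm(a)] For every test function $\Phi$ we have $|\int(\mu^I_S-1)\Phi\rd\lambda^I|\le e^{-cw}\|\Phi\|_\tau$.
\item[\rm(b)] If $\chi$ is a test function with $\|\chi\|_{\tau'}\le e^{O(w)}$, then $\int\mu^I_S|\chi|\rd\lambda^I\le e^{o(w)}(\|\chi\|_2+e^{-w})$.
\end{itemize}
\end{proposition}

\begin{proof}
We use downward induction on $w$, from $Kw$ to $w$, and prove (b) first. If $2Kw>\tau_2$, then $\mu^I_S\le e^{o(w)}$ by \eqref{Z}, and (b) is immediate. Otherwise let $S'=S\cap C_3(\tau',2Kw)$. Then $\mu^I_S\le e^{o(w)}\mu^I_{S'}$ by \eqref{Z}. Part (a) for $(S',\tau',Kw)$ gives
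\[
\Big(\int\mu^I_{S'}|\chi|\Big)^2\ll\int\mu^I_{S'}\chi^2\le\|\chi\|_2^2+e^{-cKw}\|\chi\|_{\tau'}^2,
\]
which proves (b).

By \eqref{lip}, the moves of row 3 that occur in $A$ change $W_S$ by a factor $1+O(n^3e^{-w})$. So for bounded $\Psi$ supported where $\det M\asymp1$,
\begin{equation}\label{inv}
\int\mu^I_S\Psi=\int\mu^I_S\,A\Psi+O(n^3e^{-w}).
\end{equation}
Let $\|\Phi\|_\tau\le1$. As $\mu^I_S$ has mean one on each level set of the determinant, $\int(\mu_S^I-1)\Phi=\int\mu^I_S(\Phi-\bar\Phi)$. Now apply \eqref{inv}, Lemma~\ref{mix}(a),(c), and part (b) with $\chi=A(\Phi-\bar\Phi)$.
\end{proof}

The proof uses nothing about $\Omega_n$ except its diameter and \eqref{Z}. So the proposition also holds with the indices permuted, with $W_S^{(k)}$ as the weight for the cone $C_k$.

We next split a set into three parts. Let $S\subseteq\Omega_b$, $b/K\le j\le b\le n$ and $5w\le j$. Put
\[
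S_k=S\cap C_k(\tau^j,0),\quad S_k[w]=S\cap C_k(\tau^j,2w),\quad Z_k=Z^{I\setminus\{k\}}(S_k[w]),\quad\nu_k=\frac{[W^{(k)}_{S_k[w]}]_k}{Z_k}.
\]
From now on $\B=\B^I(\tau^j,\sigma)$ with $\sigma=e^{-c_1w}$. Each statement about $\B$ holds for every sufficiently small constant $c_1>0$.

\begin{lemma}\label{split}
The kernels $\nu_1$ and $\nu_2$ are $w$-regular for every $I$, and so is $\nu_3$ if $|I|\le1$ or $S_3$ is a null set. Whenever $\nu_3$ is $w$-regular,
\begin{equation}\label{fac}
Z^I(S_1[w]\cup S_2[w]\cup S_3[w])\sim Z_1Z_2Z_3 .
\end{equation}
\end{lemma}

\begin{proof}
Define $\nu_k^a$ with $w_a$ in place of $w$ as long as $5w_a\le j$, and end the chain with 1. The domination follows from \eqref{Z}, since $|S|\ll nKj$.

If $k\in\{1,2\}$, or if $k=3$ and $|I|\le1$, one of the two rows other than $k$ is real, and the remaining one has $\tau^j$-coordinate $j$. So Proposition~\ref{flat}(a) and (B3) give $\cut{\nu^a_k-1}\le e^{-cw_a}$ on $\B^{I\setminus\{k\}}$.

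If $k\in I$, passing to $\B^I$ changes the law of $g$ and the other two rows by a density depending only on $g$. By (B4) this density is bounded where $\ell_{\tau^j}(g)\ge e^{-j/2}$. The other $g$ have probability $O(e^{-j/2})$ by Lemma~\ref{small}, while $\nu_k^a\le e^{o(j)}$. So the bounds persist. Finally, \eqref{fac} follows from (B1), (B5) and Lemma~\ref{count}.
\end{proof}

\subsection{Replacing an integer row by a real row}

It remains to treat $\nu_3$ when both of its rows are integral. In this subsection $I=\{1,2\}$, and a star marks objects that belong to the index set $\{2\}$. We perturb the first row by about the spacing between the directions of the integer vectors in its box.

Let $\sigma_0=e^{-c_0w}$, where $c_0>0$ is small in terms of the constants in Lemma~\ref{mix} and Proposition~\ref{flat}. Fix a smooth, compactly supported probability density $\psi$ on $\R^3$. For $j\ge5w$ put
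\[
T_jW(M)=\int W\Big(M_1+\sigma_0\zeta_1M_1+e^{-3j/2}\zeta_2M_2+e^{3j/2}\zeta_3\frac{M_3}{\det M},\ M_2,\ M_3\Big)\psi(\zeta)\rd\zeta .
\]
For $|j-j'|\le1$, the operator $T_{j'}$ has the form $T_j$ with a boundedly dilated $\psi$. Taking the perturbed row $y$ as a new variable gives $\int T_jW\cdot\Phi\rd\lambda^I=\int W\cdot R_j\Phi\rd\lambda^*$, where
\begin{equation}\label{R}
R_j\Phi(y,M_2,M_3)=\frac C{\sigma_0}\sum_{v\text{ primitive}}\Phi(v,M_2,M_3)\,\psi\big(\zeta(y,v,M_2,M_3)\big)
\end{equation}
and $C$ is an absolute constant. Put $t^\circ=(0,3j/2,-3j/2)$.

\begin{lemma}\label{adj}
Let $\tau=\tau^j$ and $U\ge1$. Let $\Phi$ be a test function with $\|\Phi\|_\tau\le1$ that vanishes unless $\ell_{t^\circ}\gg1/U$. Then, with $L=(U/\sigma_0)^{O(1)}$ and for $|j-j'|\le1$,
\[
\|R_{j'}\Phi\|_\tau\le L,\qquad\|\Pi(|\xi|\le e^{3j/2-w})(R_j-R_{j'})\Phi\|_2\le Le^{-w}.
\]
\end{lemma}

\begin{proof}
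Fix $g$ and $y\in B_1(g)$. Suppose that $v$ contributes to \eqref{R} for some $M_2\in B_2(g)$, and let $M=(v,M_2,g_3)$. Every other such vector has the form $\sum h_lM_l$ with $|h_l|\ll e^{-t^\circ_l}$. These vectors correspond to points in a bounded set of the lattice dual to $a_{t^\circ}^{-1}M\Z^3$, so there are $\ll U^{O(1)}$ of them. For fixed $y$ and $v$, the function $\psi(\zeta)$ has bounded derivatives in the box coordinates of $M_2$, because $e^{-3j/2}\le\sigma_0$. Expand it in a Fourier series in $M_2$, insert the product representation of $\Phi$, and sum over $v$. This gives the first bound.

Along an orbit of $u(x)$ the value of $\zeta_1$ is constant for each $v$. Each summand of $(R_j-R_{j'})\Phi$ is therefore supported in a disc of radius $O(e^{-3j/2})$ on the orbit and has integral zero there. The absolute values of the summands add up to at most $L$. Averaging with a smooth density of width $ce^{w-3j/2}$ thus gives a function that is $O(Le^{-w})$. The multiplier of this average has modulus at least $\frac12$ for $|\xi|\le e^{3j/2-w}$.
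\end{proof}

The penalties near the top of $\Omega_j$ hardly feel the perturbation, provided that they stay away from the edge $t_1=0$. Indeed, if $t\in\Omega_j\setminus C_3(\tau^j,x)$ and $t_1\ge10w$, then
\begin{equation}\label{geo}
t_2-t_1\le\tfrac32j-10w,\qquad t_1-t_3\ge\tfrac32j+10w-\tfrac x2 .
\end{equation}
To see this, put $m=\max(2t_1+t_2,\,t_1+2t_2)\in(3j-x,3j]$. Then $t_2-t_1\le m/2-t_1$ and $t_1-t_3=2t_1+t_2\ge m/2+t_1$.

\begin{lemma}\label{pert}
Let $5w\le j\le n$, $|j-j'|\le1$, $S\subseteq\Omega_j\cap\{t_1\ge10w\}$ and $Z_3^*=Z^*(S_3[w])$.
\begin{itemize}
\item[\rm(a)] The kernel $[T_jW_{S_3[w]}]_3/Z_3^*$ is $w$-regular on $\B$.
\item[\rm(b)] There is a $w$-regular kernel $\nu^+$ with $[T_{j'}W_S]_3\ll Z_3^*\nu^+$ and $|T_{j'}W_S-[T_{j'}W_S]_3|\ll n^3\sigma Z_3^*\nu^+$.
\item[\rm(c)] We have $\cut{[T_jW_S-T_{j'}W_S]_3}\le e^{-cw}Z_3^*$.
\end{itemize}
\end{lemma}

\begin{proof}
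Let $\mathcal C_U$ be the event $\ell_{t^\circ}(M_1,g_2,g_3)\le1/U$, which depends only on $(g,M_1)$. Since $t^\circ$ lies in both $C_2(\tau^j,0)$ and $C_3(\tau^j,0)$, this quantity is $\asymp\ell_{t^\circ}(M)$. So $\PP(\mathcal C_U)\ll1/U$ by Lemma~\ref{small}.

(a) Define the chain $\nu^a$ by replacing $S_3[w]$ with $S_3[w_a]$ while $5w_a\le j$, keeping $T_j$ fixed. Domination follows from \eqref{Z}. We bound the cut norms by downward induction on $a$. If $f$ vanishes on $\mathcal C_U$, then (B3), Lemma~\ref{adj} and Proposition~\ref{flat}(a) give
\[
|\E_\B[(\nu^a-1)ff']|=\Big|\int(\mu^*_{S_3[w_a]}-1)R_j\Phi\rd\lambda^*\Big|\le\Big(\frac U{\sigma\sigma_0}\Big)^{O(1)}e^{-cw_a}.
\]
The event itself contributes at most
\begin{equation}\label{crowd}
\E_\B[(1+\nu^a)\one_{\mathcal C_U}]\le e^{o(w_a)}\big(1/U+\cut{\nu^{a+1}-1}\big).
\end{equation}
Take $U=e^{c'w_a}$ with a small constant $c'$.

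(b) Let $\nu^+$ be the kernel in (a) for a density $\psi^+$ that is $\gg1$ near the supports of the dilates of $\psi$. Move $M_3$ in its box while keeping the perturbed row fixed. This changes $\zeta$ by $O(\sigma)$ and $W_S$ by a factor $1+O(n^3\sigma)$. Since $W_S\le W_{S_3[w]}$, both bounds follow.

(c) Take $U=e^{c'w}$. By (b) and \eqref{crowd} we may assume that $f$ vanishes on $\mathcal C_U$. Put $W=W_{S\setminus S_3[w]}$. By (B3) and Lemma~\ref{adj}, the quantity to be bounded is
\[
Z_3^*\Big(\frac U{\sigma\sigma_0}\Big)^{O(1)}\int\mu^*_{S_3[w]}W\Psi\rd\lambda^*,
\]
where $\|\Psi\|_{\tau^j}\le1$ and $\|\Pi(|\xi|\le e^{3j/2-w})\Psi\|_2\le e^{-w}$. By \eqref{lip} and \eqref{geo} with $x=2w$, Lemma~\ref{mix}(b) applies with $R=e^{3j/2-5w}$. So $\|A(W\Psi)\|_2\le e^{-cw}$.

With $\tau'=\tau^{j-2w/3}$, split $S\setminus S_3[w]$ into $S'\subseteq C_1(\tau',0)$ and $S''\subseteq C_2(\tau',0)$. Let $W'(M)$ be the Haar average of $W_{S'}(g_1,M_2,M_3)W_{S''}(M_1,g_2,M_3)$ over all $g\in\M$ with $M\in B(g;\tau',e^{-w})$. Then $\|W'\|_{\tau'}\ll e^{9w}$, and $|W-W'|\ll n^3e^{-w}$ where $\det M\asymp1$. So $\chi=A(W'\Psi)$ satisfies $\|\chi\|_2\le e^{-cw}$ and, by Lemma~\ref{mix}(c), $\|\chi\|_{\tau'}\le e^{O(w)}$. By \eqref{inv} and Proposition~\ref{flat}(b), the integral is $O(e^{-cw})$. This proves (c) if $c',c_0,c_1$ are small.
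\end{proof}

We now introduce the perturbation one level at a time.

\begin{proposition}\label{int}
Let $5w\le b\le n$ and $S\subseteq\Omega_b\cap\{t_1\ge10w\}$.
\begin{itemize}
\item[\rm(a)] For every test function $\Phi$ we have $|\int(W_S-T_bW_S)\Phi\rd\lambda^I|\le e^{-cw}Z^*(S)\|\Phi\|_{\tau^b}$.
\item[\rm(b)] For the splitting at $j=b$, the kernel $\nu_3$ is $w$-regular and $Z_3\sim Z_3^*$.
\end{itemize}
\end{proposition}

\begin{proof}
We first show that (a), for a given $b$ and all $w$, implies (b). Let $S^a=S_3[w_a]\cap\{t_1\ge10w_a\}$ for $5w_a\le b$. Apply (a), Lemma~\ref{pert}(a),(b) and (B2) to $S^a$, with $w_a$ in place of $w$. This gives
\[
\Big|\int\big(W_{S^a}/Z^*(S^a)-1\big)\Phi\rd\lambda^I\Big|\le e^{-cw_a}\|\Phi\|_{\tau^b}.
\]
Taking for $\Phi$ a smooth function of the determinant shows that $Z^I(S^a)=(1+O(e^{-cw_a}))Z^*(S^a)$. By (B3) and \eqref{Z}, the kernels $[\mu^I_{S^a}]_3$, followed by 1, form the required chain.

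We prove (a) by induction from $b/K$ to $b$. Let $\|\Phi\|_{\tau^b}\le1$, and put
\[
j_0=\max(5w,b/K),\qquad H_j=(T_jW_{S\cap\Omega_j})\,W_{S\setminus\Omega_j}.
\]
Then $W_S-T_bW_S$ is the sum of $W_S-H_{j_0}$ and of $O(n)$ differences $H_{j'}-H_j$ with $j_0\le j'<j\le b$ and $j-j'\le1$. For each term, split $S$ at the corresponding level, $j=j_0$ or $j$. The term then has the form $Z_3^*\,E\,W_{S_1}W_{S_2}$. We claim that there are kernels $F$ and $\nu$ of type 3 on $\B$, with $\nu$ $w$-regular, such that
\begin{equation}\label{claim}
|E-F|\le e^{-cw}\nu,\qquad|F|\ll\nu,\qquad\cut F\le e^{-cw}.
\end{equation}

For a difference $H_{j'}-H_j$, the estimates \eqref{lip} and \eqref{geo} with $x=3$ give
\[
H_{j'}=(1+O(n^3\sigma_0))\,(T_{j'}W_{S_3})\,W_{S_1}W_{S_2}.
\]
So \eqref{claim} follows from Lemma~\ref{pert}(b),(c). The term $W_S-H_{j_0}$ vanishes if $j_0=5w$, because then $S\cap\Omega_{j_0}=\emptyset$. This also starts the induction. If $j_0=b/K$, then $Z_3^*E=W_{S_3}-T_{j_0}W_{S_3}$, and we take $F=[E]_3$. Its cut norm is small by (a) at level $j_0$ and (B3). The other two bounds follow from (b) at level $j_0$, (B5) and Lemma~\ref{pert}(b). This proves \eqref{claim}.

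We integrate each term against $\Phi$ using (B2). Replace $E$ by $F$, and for $k=1,2$ replace $W_{S_k}$ by $[W^{(k)}_{S_k}]_k\le Z_k\nu_k$. By (B5) and Lemmas~\ref{count} and~\ref{split}, this costs at most $e^{-cw}Z_1Z_2Z_3^*$. For fixed $(g,M_3)$ and $D$, the function $\Phi$ is an average of products $f(M_1)f'(M_2)$. We choose a near-optimal product and absorb $f$ and $f'$ into the kernels of types 2 and 1. Lemma~\ref{count} then bounds the whole term by $e^{-cw}Z_1Z_2Z_3^*$.

It remains to compare normalizations. Let $Q$ be the supremum of $Z^I(S')/Z^*(S')$ over all $S'\subseteq\Omega_b\cap\{t_1\ge10w\}$. It is finite by \eqref{Z}. Put $S^\flat=S_1[w]\cup S_2[w]$. Applying \eqref{fac} once for $I$ and twice for $\{2\}$, and then \eqref{Z}, we get
\[
Z_1Z_2Z_3^*\sim Z^I(S^\flat)Z_3^*\le QZ^*(S^\flat)Z_3^*\sim QZ^*(S^\flat\cup S_3[w])\le e^{o(w)}QZ^*(S).
\]
Summing the $O(n)$ terms gives (a) with an additional factor $Q$. Take for $\Phi$ a smooth function of the determinant. By Lemma~\ref{pert}(a) and \eqref{Z}, $\E^IT_bW_S\le e^{o(w)}Z^*(S)$. Hence $Z^I(S)\le(e^{o(w)}+e^{-cw}Q)Z^*(S)$ for every admissible $S$. So $Q\le e^{o(w)}$, and (a) follows.
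\end{proof}

\subsection{Verification of the hypothesis}\label{sec:close}

\begin{proposition}\label{cond}
Assume \eqref{H}. For all $I\subseteq\{1,2\}$, $S\subseteq\Omega_n$, $t\in\Omega_n$ and $y\ge\varepsilon^{1/3}$,
\[
\E^I[\mu^I_S\one_{\ell_t\le y}]\ll y^3,\qquad\E^{\{1,2\}}[\mu_S^{\{1,2\}}\one_{q\ge K}]\ll1/K .
\]
\end{proposition}

\begin{proof}
We prove the first bound for $S\subseteq\Omega_b$ and $t\in\Omega_b$, by induction from $b/K$ to $b$. If $b\le5K^2$, then $\mu_S^I\le2$ by \eqref{Z}, and Lemma~\ref{small} applies.

Otherwise let $j$ be the least number $\ge b/K$ with $t\in\Omega_j$, and split $S$ at level $j$ with $w=K$. Deleting a set of area $O(nK)$ costs a factor 2, by \eqref{Z}. So we may assume that $S=\bigcup_kS_k[w]$ and that $t_1\ge10w$ on $S$. All three $\nu_k$ are now $w$-regular, by Lemma~\ref{split} and Proposition~\ref{int}(b). Let $\mathcal A$ be the event $\ell_t(M_1,M_2,g_3)\le2y$. By (B5), \eqref{fac} and Lemma~\ref{count},
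\[
\E^I[\mu^I_S\one_{\ell_t\le y}]\ll\E_\B[\nu_1\nu_2\nu_3\one_{\mathcal A}]=\E_\B[\nu_3\one_{\mathcal A}]+O(e^{-cK}).
\]
If $j=b/K$, the last expectation is $\ll\E^I[\mu^I_{S_3[w]}\one_{\ell_t\le3y}]\ll y^3$ by induction. If $j>b/K$, then $t$ lies on the boundary of $C_3(\tau^j,0)$, and hence in a second cone, say $C_2(\tau^j,0)$. Then $\mathcal A$ is contained in the event $\ell_t(M_1,g_2,g_3)\le3y$. This event depends only on $(g,M_1)$ and has probability $O(y^3)$. Since $\cut{\nu_3-1}\le e^{-cK}$, the bound follows.

The event $q\ge K$ depends only on $M_1$ and $M_2$. The same induction, always with $j=b/K$, gives the second bound.
\end{proof}

Let $\Theta(\kappa)$ be the supremum of $\E^I[\mu^I_Sp_t]/\varepsilon$ over all $I$, $S$ and $t$. For fixed $n$ these expectations are uniformly Lipschitz in $\kappa$, so $\Theta$ is continuous on $[0,K]$. Lemma~\ref{small} gives $\Theta(0)\ll1$. Proposition~\ref{cond} shows that $\Theta(\kappa)\le K$ implies $\Theta(\kappa)\le C$, with $C$ independent of $\kappa$ and $n$. For large $n$ we have $C<K$, and hence $\Theta\le C$ throughout. So \eqref{H}, and with it everything above, holds unconditionally. From now on $\kappa=K$.

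\subsection{Proof of Theorem \ref{main}}

Choose $n$ with $e^{3n}=\frac32X$.

\emph{Step 1: two rows.} Let $I=\{1,2\}$ and $S=\Omega_n\cap C_3(\tau^n,2K)\cap\{t_1\ge10K\}$. Call $M$ \emph{good} if $M^{(3)}$ satisfies
\[
q\le K,\qquad\min_{t\in\Omega_n}\ell_t\ge e^{-2}\varepsilon^{1/3},\qquad\int_{\Omega_n}\ell_t^{-3}\rd t\le Kn^2 .
\]
We claim that this has probability $1-o(1)$ under $\mu_S^I\rd\PP^I$. The first condition is covered by Proposition~\ref{cond}.

For the second, take a 1-net of $\Omega_n$ in the maximum norm, with $O(1)$ points in each unit ball. It is enough that $\ell_t\ge\varepsilon^{1/3}/e$ at each net point. Suppose the unit ball $V$ about $t$ lies in $S$. Where this inequality fails, the penalty equals 1 on all of $V$, so $\mu^I_S\le2e^{-cK}\mu^I_{S\setminus V}$ by \eqref{Z}. These net points contribute $O(n^2e^{-cK})$. The other $O(nK)$ net points contribute $O(nK\varepsilon)=o(1)$ by Proposition~\ref{cond}.

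The same proposition shows that $\min(\ell_t^{-3},e^6/\varepsilon)$ has mean $O(\ln n)$. Markov's inequality gives the third condition.

\emph{Step 2: three rows.} Let $\sigma=e^{-c_1K}$, and let $g^0$ be Haar distributed in a fixed small ball in $\SL_3(\R)$. Given $g^0$, choose $M_1,M_2,M_3$ independently and uniformly among the primitive integer vectors in $e^nB_i(g^0;0,\sigma)$. Each of these sets contains $\asymp\sigma^3e^{3n}$ such vectors. Put $g=a_{\tau^n}g^0$. The law of $(g,M_1,M_2)$ then has a bounded density, depending only on $g$, with respect to its law on $\B^I(\tau^n,\sigma)$.

So $\nu_3=[\mu^I_S]_3$ is $K$-regular on the new space, by Proposition~\ref{int}(b). The kernel $F_3=[\mu^I_S\one_{\rm good}]_3$ satisfies $0\le F_3\le\nu_3$, and $\cut{F_3-1}=o(1)$ by Step 1. Permuting the rows cyclically gives kernels $F_1$ and $F_2$ with the same properties. Lemma~\ref{count} yields $\E[F_1F_2F_3]=1+o(1)$. We fix $(g^0,M)$ with $F_1F_2F_3>0$.

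The matrix $M$ is integral, $N=\det M\sim e^{3n}$ lies in $[X,2X]$, and $q=q(M)\le K$. Let
\[
\Delta=\{v\in\R^3:\ v_i\ge t_*,\ v_1+v_2+v_3=3n\}.
\]
If $v_3$ is the largest coordinate of $v\in\Delta$, then $t=v-(0,0,3n)$ lies in $\Omega_n$, and $\ell_v(M)=\ell_t(M_1,M_2,e^{-3n}M_3)$. The box $B_3(g)$ contains $e^{-3n}M_3$. Since $F_3>0$, it also contains a third row that makes the matrix good. By (B5) and symmetry,
\begin{equation}\label{final}
\min_{v\in\Delta}\ell_v(M)\gg\varepsilon^{1/3},\qquad\int_\Delta\ell_v(M)^{-3}\rd v\ll Kn^2 .
\end{equation}

\emph{Step 3: the lattice $\mathcal L=M\Z^3$.} Suppose that $\boldsymbol0\ne\bsm\in\mathcal L$ has $r(\bsm)=y^3e^{3n}$ with $y\le\varepsilon^{1/3}$. Then $v_i=\ln(\max(1,|m_i|)/y)$ defines a point of $\Delta$ with $\ell_v\le y$. So by \eqref{final} the minimum $\rho_0$ of $r$ on $\mathcal L\setminus\{\boldsymbol0\}$ satisfies $\rho_0\gg\varepsilon N$.

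For $k\in\mathbb N_0^3$ with $k_1+k_2+k_3=3n+x$, let $N_k$ be the number of nonzero $\bsm\in\mathcal L$ with $|m_i|\le e^{k_i}$ for all $i$. Then $N_k=0$ unless $e^x\gg\varepsilon$. Cutting the box into pieces in which all differences have $r<\rho_0$ gives $N_k\ll e^x/\varepsilon$. If $v=k-\frac x3(1,1,1)$ lies in $\Delta$, a packing argument gives $N_k\ll e^x\ell_v^{-3}$. For given $x$ the points $v$ are 1-separated, and only $O((n+|x|)(\ln n+|x|))$ of them lie outside $\Delta$. So by \eqref{final} the $N_k$ with given $x$ sum to $O(e^xn^2K^6(1+|x|)^2)$. Each $\bsm$ lies in such a box with $r(\bsm)\asymp Ne^x$. Summing over $x$,
\[
\sum_{\boldsymbol0\ne\bsm\in\mathcal L}r(\bsm)^{-\alpha}\ll_\alpha N^{-\alpha}\varepsilon^{1-\alpha}n^2K^7=N^{-\alpha}n^{\alpha+1}K^{5\alpha+2}.
\]

\emph{Step 4: rank one.} Since $M^{-1}e_3=(M_1\times M_2)/N$, the class of $e_3$ generates a subgroup of index $q$ in $\Z^3/\mathcal L$. Hence $qe_i\equiv z_ie_3\pmod{\mathcal L}$ for some integers $z_1,z_2$. Put $\bsz=(z_1,z_2,1)$. If $\bsm\cdot\bsz\equiv0\pmod N$, then $\bsm'=(qm_1,qm_2,m_3)$ lies in $\mathcal L$, and $r(\bsm')\le K^2r(\bsm)$. By Step 3 and \eqref{wce},
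\[
\rho(N,\bsz)\gg\frac N{nK^7},\qquad e_{N,3,\alpha,\boldsymbol\gamma}(\bsz)\ll_{\alpha,\boldsymbol\gamma}N^{-\alpha}n^{\alpha+1}K^{9\alpha}.
\]
Since $K=n^{\delta/10}$ and $n\asymp\ln N$, the theorem follows.\qed

\section{Conclusion}

In dimension three, a single rank-1 lattice rule can reach Zaremba's conjectured exponent and improve the classical error bound by a factor $(\ln N)^{\alpha-1-\alpha\delta}$ for every smoothness $\alpha$. The exponent 1 in Theorem~\ref{main} is also the threshold conjectured by Badziahin and Velani \cite{BV} for the real analogue, so we expect it to be best possible. We do not prove this.

The theorem falls short of the full conjecture \eqref{conj} in three respects. It loses a factor $(\ln N)^\delta$, it does not prescribe $N$, and it is restricted to $s=3$. For $s\ge4$ the graph becomes a hypergraph, and no single perturbation has the property \eqref{geo}. The proof is also an existence proof, and we do not know whether a component-by-component search can reach these bounds.

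\section*{Appendix}

\subsection*{The proof of Lemma \ref{small}}

Put $R_i=ye^{t_i}$. We bound the probability that $M\Z^3$ has a nonzero point with $|m_i|\le R_i$ for all $i$.

For $I=\emptyset$ the measure is Haar measure, and Siegel's mean value formula gives $O(R_1R_2R_3)$.

For $I=\{2\}$ we may take $M_2=e_2$. The points with $m_2=0$ form a Haar random unimodular planar lattice. Those with a given $m_2\ne0$ form a uniformly random translate of it. The expected number of points is therefore $O(R_1R_3(1+R_2))$. The case $I=\{1\}$ is symmetric.

For $I=\{1,2\}$, each class of determinant $D$ has a unique representative
\[
M_1=(1,0,0),\qquad M_2=(a,q,0),\qquad M_3=\tfrac Dq(\theta_1,\theta_2,1),
\]
with $0\le a<q$, $\gcd(a,q)=1$ and $\theta\in[0,1)^2$. The measure is proportional to $q^{-3}D^2\rd D\rd\theta$. So $\PP^I$ is finite and $\PP^I(q\ge y)\ll1/y$.

Let $D=1$. A point with $m_1=m_2=0$ requires $q\ge1/R_3$, which has probability $O(R_3)$. A given pair $(m_1,m_2)\ne(0,0)$ requires $m_2\equiv am_1\pmod q$, which holds for at most $\gcd(m_1,m_2,q)$ values of $a$. The corresponding $m_3$ is uniform modulo $1/q$. The number of nonzero pairs divisible by $d$ is $O((1+R_1)(1+R_2)/d)$. These points therefore have total probability
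\[
\ll R_3\sum_{q\ge1}q^{-2}\sum_{d\mid q}(1+R_1)(1+R_2)\ll R_3(1+R_1)(1+R_2).
\]
Since $t_1+t_2+t_3=0$, these are the stated bounds.\qed

\subsection*{The proof of Lemma \ref{count}}

By symmetry it is enough to prove the bound with $\cut{F_1}$. We use induction on the common length $J$ of the chains. If $J=0$, then $|F_2|,|F_3|\le2$, and fixing $M_1$ gives the bound $4\cut{F_1}$.

Let $J\ge1$, and let $\eta=e^{-cw}$ bound all $\cut{\nu_k-1}$. Write $\E_1$ for the average over $M_1$. Let $\mathcal P$ be the convex hull of the products $f(g,M_1)f'(g,M_3)$ with $|f|,|f'|\le1$. It is closed under multiplication. So for $\phi\in\mathcal P$, the functions $\E_1[1+\nu_2]$ and $\E_1[(1+\nu_2)\phi^2]$ are within $\eta$ of $2$ and $2\E_1\phi^2$ in $L^1$. By Cauchy--Schwarz in $M_1$,
\[
\E[F_2\phi]\le\E[(1+\nu_2)|\phi|]\le2\,\E\big[(\E_1\phi^2)^{1/2}\big]+O(\eta^{1/2})=\max_{G\in\mathcal G}\E[G\phi]+O(\eta^{1/2}).
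\]
Here $\mathcal G$ is the set of functions $G(g,M_1,M_3)$ with $\E_1G^2\le4$ almost everywhere. It is convex and weakly compact in $L^2$. The minimax theorem gives $G\in\mathcal G$ with $\cut{F_2-G}\ll\eta^{1/2}$. Setting $G$ to zero where $|G|>U$ changes it by at most $4/U$ in $L^1$. Treating $F_3$ in the same way, we obtain kernels $G_2,G_3$ with
\[
\E_1G_k^2\le4,\qquad|G_k|\le U_k,\qquad\cut{F_k-G_k}\ll1/U_k,\qquad U_2=\eta^{-1/4},\quad U_3=\eta^{-1/2}.
\]

Now write
\[
F_1F_2F_3=F_1(F_2-G_2)F_3+F_1G_2(F_3-G_3)+F_1G_2G_3 .
\]
We have $1+\nu_k\le e^{o(w)}(1+\nu_k^1)$, and $\nu^1_k$ is $Kw$-regular with a shorter chain. After rescaling, the induction hypothesis bounds the means of the first two terms by
\[
e^{o(w)}(1/U_2+U_2/U_3)+e^{O(w)-cKw}\le e^{-c'w}.
\]
For fixed $g$, the function $\E_1[G_2G_3]$ is the inner product of two vectors of norm at most 2, one depending on $M_2$ and the other on $M_3$. Grothendieck's inequality \cite{Pis} says that the correlation of a kernel with such an inner product is at most an absolute constant times its cut norm. Averaging over $g$ bounds the mean of the third term by $O(\cut{F_1})$.\qed

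\end{document}
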